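\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
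\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\vol}{vol}
\title[Ricci regularity in Yau's embedding question]{The sharp Ricci regularity in Yau's bounded-mean-curvature embedding question}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 53C20, 53C21}
\keywords{Isometric embeddings, Ricci curvature, mean curvature, Dini condition, ternary quartics}
\begin{document}
\begin{abstract}
Yau asked for a Euclidean isometric embedding with bounded mean curvature of any complete manifold with bounded Ricci curvature and positive injectivity radius. Cheng showed that none need exist. We prove that if the mean oscillation of the Ricci tensor is also bounded by a modulus $\omega$, then the answer is positive exactly when $\int_0^1\omega(r)\,dr/r<\infty$. This holds in every dimension $n\ge2$. The same criterion is valid for the pointwise oscillation if and only if $n\ge4$. In dimension three, the pointwise modulus $|\log r|^{-\alpha}$ allows counterexamples for $\alpha<3/5$ and guarantees an embedding for $\alpha>3/4$. The three-dimensional results come from the ways in which a nonnegative ternary quartic is a sum of squares.
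\end{abstract}
\maketitle

\section{Introduction}

By Nash's theorem, a smooth Riemannian manifold is isometric to a submanifold of some $\R^N$ \cite{Nash56}. Yau's Problem~52 asks whether the mean curvature vector $H$ can be kept bounded if the manifold is complete and has bounded Ricci curvature and positive injectivity radius \cite[p.~681]{Yau}. We call a smooth connected manifold with these three properties \emph{admissible}. Cheng gave counterexamples with unbounded full curvature for $n\ge4$ \cite{ChengA}, and with bounded full curvature for $n\ge2$ \cite{ChengB}. We determine how much regularity of the Ricci tensor has to be added to obtain a positive answer.

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. It is \emph{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$. Let $(M,g)$ be admissible, and let $\mathsf P_{pq}$ be parallel transport along the shortest geodesic from $p$ to $q$. For $r<\inj(M,g)$ put
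\begin{align*}
 \osc_g(r)&=\sup_{d(p,q)\le r}|\Ric_q-\mathsf P_{pq}\Ric_p|,\\
 \mo_g(r)&=\sup_p\ \inf_{S\in S^2T_p^*M}\frac1{\vol B(p,r)}\int_{B(p,r)}|\Ric_q-\mathsf P_{pq}S|\,d\vol(q).
\end{align*}
Thus $\mo_g\le\osc_g$. Bounds of the form $O(\omega)$ refer to $r\to0$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\omega$ be a modulus.
\begin{enumerate}
\item[(a)] If $\omega$ is Dini, every admissible $n$-manifold with $\mo_g=O(\omega)$ has a smooth proper isometric embedding into $\R^{N(n)}$ with bounded second fundamental form.
\item[(b)] If $\omega$ is not Dini, there is an admissible metric on $\R^n$ with $\mo_g=O(\omega)$ and $\sup|\Rm_g|<\infty$ that has no $C^2$ isometric immersion with bounded mean curvature into any $\R^N$.
\item[(c)] If $\omega$ is not Dini and $n\ge4$, there is an admissible metric on $\R^n$ with $\osc_g=O(\omega)$ and $\sup|\Rm_g|=\infty$. It has no such immersion either.
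\end{enumerate}
\end{theorem}

Part (c) strengthens \cite[Theorem~1.1]{ChengA}, and its hypothesis on $\omega$ is optimal by (a) and the Gauss equation. In dimension three the pointwise problem has a different threshold. For $\alpha>0$, let $\omega_\alpha$ be a modulus equal to $|\log r|^{-\alpha}$ near $0$. It is Dini exactly when $\alpha>1$.

\begin{theorem}\label{thm:three}
\begin{enumerate}
\item[(a)] If $\alpha>3/4$, every admissible three-manifold with $\osc_g=O(\omega_\alpha)$ has a smooth proper isometric embedding with bounded second fundamental form into a Euclidean space of universal dimension.
\item[(b)] If $\alpha<3/5$, there is an admissible metric on $\R^3$ with $\osc_g=O(\omega_\alpha)$ that has no $C^2$ isometric immersion with bounded mean curvature into any $\R^N$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
In each dimension $n\ge2$, the moduli $\omega$ for which Yau's question has a positive answer under the condition $\mo_g=O(\omega)$ are exactly the Dini moduli. The same statement for $\osc_g$ is true if and only if $n\ge4$.
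\end{corollary}

\begin{remark}\label{rem}
Write $\delta$ for the Euclidean metric. In part (b) of both theorems, $|g-\delta|+|Dg|+|\Rm_g|$ can be kept below any given positive continuous function on $\R^n$. So curvature decay at infinity, however fast, does not help. Theorem~\ref{thm:three} leaves the range $3/5\le\alpha\le3/4$ undecided.
\end{remark}

Sections~\ref{sec:obstruction}--\ref{sec:global} contain the counterexamples. We use two nonnegative quadratic forms in the Hessian of the immersion, whose difference is a curvature component up to a small error. Each form is almost preserved on passing to a suitable thin slab. We raise the curvature on slabs adapted to the first form and lower it on slabs adapted to the second. Every such cycle forces the Hessian to grow. The descent through thin regions goes back to Burago--Kleiner \cite{BK} and McMullen \cite{McMullen}, and was applied to sums of Jacobians in \cite{Takac,ChengB}. The new ingredient is the pair of forms. It gives a gain that is linear in the change of curvature, however gradually that change is made. Theorem~\ref{thm:main}(c) is a direct modification of Cheng's construction in \cite{ChengA}.

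Section~\ref{sec:dini} proves Theorem~\ref{thm:main}(a) by G\"unther's perturbation method \cite{Gunther}, in the paraproduct form that originates with H\"ormander \cite{Hormander}. Section~\ref{sec:three} treats dimension three, where the increments at different scales are not summable. We choose each increment almost orthogonal to the gradient of a convex function of the current state. This idea appears in Uchiyama's decomposition of BMO \cite{Uchiyama} and in Blackwell's approachability theorem \cite{Blackwell}. Hilbert's theorem on ternary quartics \cite{Hilbert} then lets us keep the map nondegenerate by adding Nash's spirals \cite{Nash54}.

Earlier positive results assume more regularity. Jacobowitz embeds compact manifolds with $C^{2,\beta}$ metrics in the class $C^{2,\beta}$ \cite{Jacobowitz}. Petrunin obtains uniformly smooth immersions of complete manifolds when the injectivity radius is positive and the curvature is bounded together with all its covariant derivatives \cite{Petrunin}. Moduli of mean oscillation were studied by Spanne \cite{Spanne}, and Dini mean oscillation is a known sufficient condition for $C^2$ estimates in linear elliptic theory \cite{DongKim}.

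\section{The obstruction from two sums of squares}\label{sec:obstruction}

We write $\|\cdot\|$ for the supremum norm and $\star$ for unspecified contractions. For a symmetric tensor field $h$ and an $\R^N$-valued symmetric matrix $A$, set
\begin{align*}
 (\cL h)_{abcd}&=\tfrac12(\partial_{ad}h_{bc}+\partial_{bc}h_{ad}-\partial_{ac}h_{bd}-\partial_{bd}h_{ac}),\\
 \cR(A)_{abcd}&=A_{ac}\cdot A_{bd}-A_{ad}\cdot A_{bc}.
\end{align*}
Direct differentiation gives
\begin{equation}\label{eq:gauss}
 \Rm_g=\cL g+g^{-1}\star Dg\star Dg,\qquad \cL(F^*\delta)=\cR(D^2F).
\end{equation}
By mollification, the second identity holds in distributions for $F\in C^2$.

A quadratic form $Q$ on real symmetric matrices acts on $\R^N$-valued ones by summation over the components. Thus $|Q(A)|\le|Q||A|^2$, where $|Q|$ is its norm. Fix a smooth probability density $\varphi$ supported in the unit ball, and put $\varphi_r=r^{-n}\varphi(\cdot/r)$.

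\begin{lemma}\label{lem:descent}
Let $F\in C^2(\R^n,\R^N)$ with $\|D^2F\|\le L$, and put $F_r=\varphi_r*F$, $A_r=D^2F_r$. Let $Q,Q'$ be nonnegative quadratic forms with
\[
 Q'-Q=\Phi\circ\cR+E,\qquad Q'(\xi\otimes\xi)=0,
\]
where $\Phi$ is linear, $E$ is quadratic, and $|\xi|=1$. Let $m$ be large and $0<r'\le d\le r/m^2$. For every $x$ there is $x'$ with $\xi\cdot x'\in d\Z$, $|x'-x|\le3r/2$, and
\[
 Q'(A_{r'}(x'))\ge Q(A_r(x))+\Phi\bigl(\varphi_r*\cR(D^2F)(x)\bigr)-L^2(|E|+C/m).
\]
The constant depends only on $n$ and on a bound for $|Q|,|Q'|,|\Phi|$.
\end{lemma}

\begin{proof}
Put $\rho=r/m$. Subtracting a linear map, assume $DF(x)=0$. Since $\|DF_\rho-DF\|\le L\rho$, we have $|F_\rho^*\delta-F^*\delta|\le CL^2r\rho$ on $B(x,r)$. Moving derivatives onto $\varphi_r$ and using \eqref{eq:gauss} gives
\[
 \varphi_r*A_\rho(x)=A_r(x)+O(L/m),\qquad
 \varphi_r*\cR(A_\rho)(x)=\varphi_r*\cR(D^2F)(x)+O(L^2/m).
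\]
Average $Q'(A_\rho)$ against $\varphi_r(x-\cdot)$ and apply Jensen's inequality to $Q$. This yields a point $y$ with $|y-x|\le r$ at which $Q'(A_\rho(y))$ satisfies the asserted lower bound.

Now normalize $DF(y)=0$ instead. On $\Sigma=\{z:\xi\cdot z\in d\Z\}$, let $\mu$ be surface measure multiplied by $d\cdot\varphi_\rho(y-z)$. Its mass is a Riemann sum in the direction $\xi$, and equals $1+O(d/\rho)$. For a unit vector $v\perp\xi$, integration by parts within $\Sigma$ gives
\[
 \int A_{r'}(v,\cdot)\,d\mu=d\cdot\int_\Sigma(\partial_v\varphi_\rho)(y-z)\,DF_{r'}(z).
\]
The last integrand is supported in $\overline B(y,\rho)$ and has gradient $O(L\rho^{-n-1})$. Hence this Riemann sum equals
\[
 \varphi_\rho*A_{r'}(y)(v,\cdot)+O(Ld/\rho)=A_\rho(y)(v,\cdot)+O(L/m).
\]
Since $Q'\ge0$, the matrix $\xi\otimes\xi$ lies in its kernel. So $Q'(A)$ depends only on the components $A(v,\cdot)$ with $v\perp\xi$. Jensen's inequality now gives $x'\in\operatorname{supp}\mu$ with $Q'(A_{r'}(x'))\ge Q'(A_\rho(y))-CL^2/m$.
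\end{proof}

For a vector $\xi$ and a symmetric matrix $b$, let $J(\xi,b)$ be the constant tensor $\cL(\frac12(\xi\cdot x)^2b)$. With $\xi\wedge v=\xi\otimes v-v\otimes\xi$, one has
\begin{equation}\label{eq:J}
 J(\xi,v\otimes v)=-\tfrac12(\xi\wedge v)^{\otimes2}.
\end{equation}

\begin{lemma}\label{lem:chain}
Let $n\ge2$ and $\kappa=1/3$, or let $n=3$ and $\kappa=3/5$. For arbitrarily large $m$ there are unit vectors $\xi_1,\dots,\xi_m$, symmetric matrices $b_1,\dots,b_m$, and nonnegative forms $Q_0,\dots,Q_m$ with
\[
 Q_j(\xi_j\otimes\xi_j)=0,\qquad Q_j-Q_{j-1}=\Phi_j\circ\cR+E_j\qquad(1\le j\le m),
\]
such that the tensors $R_j=\sum_{i\le j}J(\xi_i,b_i)$, $R_0=0$, satisfy
\[
 |b_j|+|R_j|+|Q_j|+|\Phi_j|\le C,\qquad \sum_j|E_j|\le C,\qquad \sum_j\Phi_j(R_{j-1})\ge m^\kappa.
\]
Here $C$ is independent of $m$.
\end{lemma}

\begin{proof}
Let $t=1/\nu$, where $\nu$ is a large integer, and let $R^*=(e_1\wedge e_2)^{\otimes2}$. The sequence consists of $\nu^3$ identical cycles. In the first half of a cycle $Q_j=Q$, and $R_j$ moves from $0$ to $R^*$. In the second half $Q_j=Q'$, and $R_j$ returns to $0$. We put $Q_0=Q$, and $\Phi_j=0$, $E_j=0$ when the form does not change. We shall have $Q'-Q=\Phi\circ\cR+E$ with $|E|\le Ct^3$. The change from $Q$ to $Q'$ occurs at $R_{j-1}=R^*$, and the reverse change at $R_{j-1}=0$. Therefore $\sum|E_j|\le C$ and $\sum\Phi_j(R_{j-1})=\nu^3\Phi(R^*)$.

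For $\kappa=1/3$, take
\[
 Q=(A_{11}-t^2A_{22})^2+2t^2(A_{12}-tA_{22})^2,\qquad Q'=A_{11}^2.
\]
They vanish at $\xi\otimes\xi$ for $\xi=te_1+e_2$ and $\xi=e_2$ respectively, and
\[
 Q'-Q=2t^2\cR_{1212}+4t^3A_{12}A_{22}-3t^4A_{22}^2.
\]
By \eqref{eq:J}, one step suffices for each half cycle. Thus $m=2\nu^3$ and $\nu^3\Phi(R^*)=2\nu\ge m^{1/3}$.

For $\kappa=3/5$, take
\begin{align*}
 Q={}&(A_{11}+7A_{22}+29tA_{23}-228t^2A_{33})^2+160(A_{12}-tA_{13})^2\\
 &+445(A_{22}-5tA_{23}+4t^2A_{33})^2,\\
 Q'={}&(A_{11}+17A_{22}-131tA_{23}-148t^2A_{33})^2+140A_{12}^2+205(A_{22}+tA_{23})^2.
\end{align*}
Expanding the squares gives
\begin{align*}
 Q'-Q={}&20\cR_{1212}-320t\cR_{1213}+160t^2\cR_{1313}-5400t^2\cR_{2323}\\
 &+69800t^3A_{23}A_{33}-37200t^4A_{33}^2.
\end{align*}
For $\xi=(tz,1)$ with $z\in\R^2$, the form $Q$ vanishes at $\xi\otimes\xi$ when $z=(0,4)$ or $(\pm\sqrt{192},1)$. The form $Q'$ does so when $z=(0,-1)$ or $(\pm\sqrt{148},0)$.

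Let $z_1,z_2,z_3$ be either triple. The vectors $\zeta_i=(z_i,1)$ are independent. The three products $\zeta_i\wedge\zeta_l$ form a basis of $\Lambda^2\R^3$, and any two have a common factor. By polarization, $R^*$ is a linear combination of tensors $(\zeta_i\wedge v)^{\otimes2}$. Subtracting a multiple of $\zeta_i$ from $v$, we may assume $v_3=0$. Hence $R^*=\sum_iJ(\zeta_i,b_i^*)$ for matrices $b_i^*$ with zero third row and column. Apply $\operatorname{diag}(t,t,1)$ to all four indices and divide by $t^2$. The result is
\[
 \sum_{i=1}^3J\bigl((tz_i,1),b_i^*\bigr)=t^2R^*.
\]
A half cycle consists of $\nu^2$ repetitions of these three steps, with the appropriate sign. The $R_j$ remain bounded, and normalizing the vectors changes the matrices by bounded factors. Thus $m=6\nu^5$ and $\nu^3\Phi(R^*)=20\nu^3\ge m^{3/5}$.
\end{proof}

\section{Local perturbations with controlled oscillation}\label{sec:local}

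For a tensor field $f$ on $\R^n$, put
\[
 [f]_\omega=\sup_{x\ne y}\frac{|f(x)-f(y)|}{\omega(|x-y|)},\qquad
 [f]^*_\omega=\sup_{x,r}\ \inf_S\frac1{\omega(r)|B(x,r)|}\int_{B(x,r)}|f-S|,
\]
where $S$ is constant. We often use that $\omega(r)/r$ is nonincreasing.

Take the data of Lemma~\ref{lem:chain}. Suppose that we have scales and smooth functions $\phi_j:\R\to[-1,1]$, $1\le j\le m$, such that
\begin{equation}\label{eq:scales}
\begin{gathered}
 r_0=1,\qquad d_j\le r_{j-1}/m^2,\qquad r_j\le d_j/20,\\
 \phi_j\text{ has period $d_j$ and mean zero},\qquad \phi_j=1\text{ on }[-4r_j,4r_j].
\end{gathered}
\end{equation}
Let $\psi_j$ be the periodic function of mean zero with $\psi_j''=\phi_j$. Then $|\psi_j'|\le d_j$ and $|\psi_j|\le d_j^2$. Put $\Sigma_0=\{0\}$ and $\Sigma_j=\{\xi_j\cdot x\in d_j\Z\}$. Choose cutoffs $0\le\theta_j\le1$ that equal $1$ within distance $3r_j$ of $\Sigma_j$, vanish beyond distance $4r_j$, and satisfy $\|D^l\theta_j\|\le Cr_j^{-l}$ for $l\le3$. The products $\chi_j=\theta_0\cdots\theta_{j-1}$ satisfy $\|D^l\chi_j\|\le Cr_{j-1}^{-l}$, since the scales decrease geometrically. Define
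\begin{equation}\label{eq:h}
 h(x)=\sum_{j=1}^m\chi_j(x)\psi_j(\xi_j\cdot x)b_j.
\end{equation}
This tensor is smooth and supported in $\overline B(0,4)$.

\begin{proposition}\label{prop:block}
One has $\|h\|+\|Dh\|+\|Dh\|\|D^2h\|+\|\cL h\|\le C$. If $\eps>0$, $F\in C^2(\R^n,\R^N)$, and $F^*\delta=\delta+\eps h$ on $B(0,4)$, then
\[
 \|D^2F\|^2\ge c\,\eps m^\kappa.
\]
The constants $c,C>0$ depend only on $n$.
\end{proposition}

\begin{proof}
The product rule gives $\|h\|+\|Dh\|\le Cm^{-2}$, $\|D^2h\|\le Cm$, and
\begin{equation}\label{eq:Lh}
 \cL h=\sum_j\bigl(\chi_j\phi_j(\xi_j\cdot x)(R_j-R_{j-1})+\mathcal E_j\bigr),\qquad
 \|\mathcal E_j\|\le\frac{Cd_j}{r_{j-1}},\quad\|D\mathcal E_j\|\le\frac C{r_{j-1}}.
\end{equation}
At a given point, the numbers $\chi_j(x)$ decrease with $j$. If $k$ is the last index with $\chi_k(x)\ne0$, then $\phi_j(\xi_j\cdot x)=1$ for $j<k$. Summation by parts therefore bounds $\cL h$ by a constant.

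Suppose $L=\|D^2F\|<\infty$. Starting at $x_0=0$, apply Lemma~\ref{lem:descent} successively with $(Q_{j-1},Q_j)$ and $(r,d,r')=(r_{j-1},d_j,r_j)$. We obtain $x_j\in\Sigma_j$ with $|x_j-x_{j-1}|\le3r_{j-1}/2$. For $i\le j$ it follows that $B(x_j,r_j)\subset B(x_i,3r_i)$. On $B(x_j,r_j)$, the first $j$ terms of \eqref{eq:h} thus contribute exactly $R_j$ to $\cL h$. For $j<m$, the sum of the other terms of \eqref{eq:h} is $O(d_{j+1}^2)$. Hence
\[
 \varphi_{r_j}*\cR(D^2F)(x_j)=\eps\,\varphi_{r_j}*\cL h(x_j)=\eps R_j+O(\eps m^{-4}).
\]
Adding the $m$ inequalities gives
\[
 CL^2\ge Q_m(A_{r_m}(x_m))\ge\eps(m^\kappa-Cm^{-3})-CL^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:profiles}
Let $\omega$ be a modulus. The data in \eqref{eq:scales} can be chosen so that
\begin{equation}\label{eq:pointwise}
 [\cL h]_\omega\le C/\omega\bigl((20m^2)^{-m}\bigr).
\end{equation}
If $\omega$ is not Dini, they can instead be chosen so that $[\cL h]^*_\omega\le C$.
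\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $|\zeta|\le1$, $\int\zeta=0$, and $\zeta=1$ on $[-\frac15,\frac15]$. For the first assertion, take equality in the conditions on the scales, and let $\phi_j$ be the $d_j$-periodic extension of $\zeta(s/d_j)$. Then $r_m=(20m^2)^{-m}$ and $\|D\cL h\|\le C/r_m$. Since $\min\{1,r/r_m\}\le\omega(r)/\omega(r_m)$, we obtain \eqref{eq:pointwise}.

If $\omega$ is not Dini, then $\omega(r)/r\to\infty$ as $r\to0$. Given $r_{j-1}$, choose $d=d_j\le r_{j-1}/m^2$ so small that
\begin{equation}\label{eq:dsmall}
 r/r_{j-1}\le\omega(r)/m\qquad(r\le d).
\end{equation}
Since $\sum_k\omega(2^{-k}d)=\infty$, there are numbers $0\le c_k\le\omega(2^{-k}d)/m$, $0\le k\le K$, with sum $1$. Let $\phi_j$ be the $d$-periodic extension of $\sum_kc_k\zeta(2^ks/d)$, and put $r_j=2^{-K}d/20$. This profile is a variant of Spanne's extremal function \cite{Spanne}.

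Consider $\chi_j\phi_j(\xi_j\cdot x)$ on a ball of radius $r$. A term with $2^{-k}d\le r$ is bounded by $\omega(r)/m$, and is supported on a fraction at most $C2^{-k}\max\{1,d/r\}$ of the ball. Together these terms have mean absolute value at most $C\omega(r)/m$. The other terms occur only if $r<d$. At each point at most two of them have nonzero derivative, and $c_k2^k/d\le\omega(r)/(mr)$. By \eqref{eq:dsmall}, their sum multiplied by $\chi_j$ has oscillation at most $C\omega(r)/m$. The oscillation of $\mathcal E_j$ is at most $C\min\{r,d\}/r_{j-1}\le C\omega(r)/m$. Summing over the $m$ indices in \eqref{eq:Lh} finishes the proof.
\end{proof}

For $n\ge4$ we use a different perturbation. Let $W\ne0$ be an algebraic curvature tensor on $\R^n$ with zero Ricci contraction. Following \cite[\S3]{ChengA}, put $\Psi_{ab}=\sum W_{acbd}x_cx_d$. The curvature symmetries give $\cL\Psi=-3W$. Take a cutoff $\chi$ equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$, and put
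\begin{equation}\label{eq:weyl}
 h^K(x)=a\sum_{k=0}^K\omega(2^{-k})\chi(2^kx)\Psi(x).
\end{equation}

\begin{lemma}\label{lem:weyl}
For a small fixed $a>0$, the metrics $g=\delta+h^K$ satisfy, uniformly in $K$,
\[
 \|g-\delta\|+\|Dg\|\le\tfrac12,\qquad\|\Ric_g\|+[\Ric_g]_\omega\le C,\qquad|\Rm_g(x)|\le C\log^+(1/|x|).
\]
Moreover, $\Rm_g(0)=-3a\sum_{k\le K}\omega(2^{-k})W$.
\end{lemma}

\begin{proof}
For $0<|x|\le1/2$, counting the nonzero terms gives
\[
 |D^lh^K|\le Ca|x|^{2-l}\log(1/|x|)\quad(l\le2),\qquad|D^3h^K|\le Ca/|x|.
\]
With \eqref{eq:gauss}, this proves the assertions about $g$ and $\Rm_g$. Let $\tr\cL h^K$ denote the Euclidean Ricci contraction. The same bounds show that
\[
 \Ric_g-\tr\cL h^K=(g^{-1}-\delta)\star D^2h^K+g^{-1}\star g^{-1}\star Dh^K\star Dh^K
\]
is uniformly bounded and Lipschitz. Finally, $\tr\cL h^K=a\sum_k\omega(2^{-k})f(2^kx)$, where $f=\tr\cL(\chi\Psi)$ is supported in $1/4\le|x|\le1/2$. Boundedly many terms are nonzero at $x$ or $y$. For $r=|x-y|$, each changes by at most $C\omega(2^{-k})\min\{1,2^kr\}\le C\omega(r)$.
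\end{proof}

\section{The complete counterexamples}\label{sec:global}

Suppose that $\Ric_g$ is bounded, and work in coordinates where $\frac12\delta\le g\le2\delta$ and $|Dg|\le C$. Parallel transport over a distance $r$ differs from the identity matrix by $O(r)$, which is $O(\omega(r))$. Geodesic and coordinate balls are comparable. Consequently, the conditions $\osc_g=O(\omega)$ and $\mo_g=O(\omega)$ are equivalent to the corresponding conditions on the coordinate components of $\Ric_g$.

We use two results of Cheng. First, the second fundamental form of a $C^2$ isometric immersion of a smooth metric satisfies $|\mathrm{II}|^2=n^2|H|^2-\Scal_g$ and $|\Rm_g|\le2|\mathrm{II}|^2$ \cite[\S2]{ChengA}. Since $\partial_{ab}F=\mathrm{II}_{ab}+\Gamma_{ab}^c\partial_cF$, a bound for $H$ gives a bound for $D^2F$ in the coordinates above. Second, a smooth metric on $\R^n$ that is uniformly equivalent to $\delta$ and has bounded Christoffel symbols has positive injectivity radius, provided that
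\begin{equation}\label{eq:inj}
 \ell\,\sup_\gamma\int_0^\ell|\Rm_g|(\gamma(s))\,ds\longrightarrow0\qquad(\ell\to0),
\end{equation}
where $\gamma$ ranges over unit-speed geodesics \cite[Proposition~5.2]{ChengA}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b),(c) and Theorem~\ref{thm:three}(b)]
Put $p_i=12ie_1$ and
\[
 g=\delta+\sum_{i\ge1}h_i(x-p_i).
\]
In each case the $h_i$ are supported in $\overline B(0,4)$ and satisfy $\|h_i\|+\|Dh_i\|\le1/2$. So $g$ is smooth and complete.

For Theorem~\ref{thm:main}(b), choose any sufficiently small $\eps_i>0$, and then $m_i$ with $\eps_im_i^{1/3}\to\infty$. Let $h_i=\eps_ih$, where $h$ is given by \eqref{eq:h} with $\kappa=1/3$, $m=m_i$, and the second choice in Lemma~\ref{lem:profiles}. For Theorem~\ref{thm:three}(b), use $\kappa=3/5$, the first choice in that lemma, large $m_i\to\infty$, and
\[
 \eps_i=\bigl(m_i\log(20m_i^2)\bigr)^{-\alpha}.
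\]
Then $\eps_im_i^{3/5}\to\infty$, because $\alpha<3/5$.

In both cases the term $g^{-1}\star Dg\star Dg$ in \eqref{eq:gauss} is bounded and Lipschitz, by Proposition~\ref{prop:block}. Thus $\Rm_g$ and $\Ric_g$ are bounded and have the required oscillation, and \eqref{eq:inj} holds. An immersion with bounded $H$ would satisfy $\infty>\|D^2F\|^2\ge c\,\eps_im_i^\kappa$ for all $i$, which is impossible. Each $\eps_i$ can be taken as small as we wish. This proves the decay claimed in Remark~\ref{rem}.

For Theorem~\ref{thm:main}(c), let $h_i$ be \eqref{eq:weyl} with $K=i$. By Lemma~\ref{lem:weyl}, the Ricci tensor is bounded, $\osc_g=O(\omega)$, and $|\Rm_g(p_i)|\to\infty$. We verify \eqref{eq:inj} as in \cite[\S4]{ChengA}. A short unit-speed geodesic meets at most one of the supports, with center $p_i$ say. Its coordinate acceleration is bounded, so $\gamma(s)\cdot\gamma'(0)$ increases at a rate bounded below. Hence $|\gamma(s)-p_i|\ge c|s-s_0|$ for some $s_0\in[0,\ell]$, and the integral in \eqref{eq:inj} is $O(\ell\log(1/\ell))$. So $g$ is admissible. A bound for $H$ would bound $\Rm_g$.
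\end{proof}

\section{Embeddings under the Dini condition}\label{sec:dini}

Let $S_j$, $j\ge0$, be the usual dyadic smoothing operators, with symbols equal to $1$ for $|\xi|\le2^j$ and $0$ for $|\xi|\ge2^{j+1}$. Put $S_{-1}=0$ and $\Delta_j=S_j-S_{j-1}$. The Besov space $\cB=B^2_{\infty,1}$ has norm $\|v\|_\cB=\sum4^j\|\Delta_jv\|$. It is a Banach algebra, and its norm dominates the $C^2$ norm. If $f_j$ has spectrum in $\{|\xi|\le2^{j+2}\}$, then
\begin{equation}\label{eq:sum}
 \Bigl\|\sum f_j\Bigr\|_\cB\le C\sum4^j\|f_j\|;
\end{equation}
see \cite[Chapter~2]{BCD}. Let $C_b^\infty$ consist of the smooth functions that are bounded with all their derivatives. For symmetric tensors, define
\[
 \cN(h)=\sum_{j\ge0}\bigl(2^j\|\Delta_jh\|+\|\Delta_j\cL h\|\bigr).
\]
Write $(\cD X)_{ab}=\partial_aX_b+\partial_bX_a$ and $(\tr\cL h)_{ab}=\sum_c(\cL h)_{acbc}$. Then $\cL\cD=0$, and
\begin{equation}\label{eq:split}
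 \sum_c\partial_{cc}h=-2\tr\cL h+\cD\bigl(\operatorname{div}h-\tfrac12\nabla\tr h\bigr).
\end{equation}

Define $T:\R^n\to\mathbb C^{n^2}=\R^{2n^2}$ by $T(x)=(2n-1)^{-1/2}(e^{i\zeta\cdot x})_\zeta$, where $\zeta$ runs through the vectors $e_a$ and $e_a\pm e_b$, $a<b$. Then $T^*\delta=\delta$ and $\partial_aT\cdot\partial_{bc}T=0$. The vectors $\partial_aT$ and $\partial_{ab}T$, $a\le b$, have a constant Gram matrix. It is invertible because the $\zeta\otimes\zeta$ span the symmetric matrices.

\begin{proposition}\label{prop:perturb}
There is $\eta_n>0$ with the following property. If $h\in C_b^\infty$, $\|h\|\le\eta_n$, and $\cN(h)\le\Lambda$, then $\delta+h=F^*\delta$ for a smooth map $F:\R^n\to\R^{2n^2}$ with $\|D^2F\|\le C(n,\Lambda)$.
\end{proposition}

\begin{proof}
For an integer $l\ge0$, we have $\cN(h(2^{-l}\cdot))\le C\|h\|+2^{-l}\Lambda$. After a dilation depending on $\Lambda$, we may therefore assume that $\cN(h)$ is small. Apply $1-S_0$ and the inverse Laplacian to \eqref{eq:split}, and add $S_0h$. This gives
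\[
 h=h^\circ+\cD X,\qquad h^\circ,X\in C_b^\infty,\qquad\|h^\circ\|_\cB+\|X\|_\cB\le C\cN(h).
\]
For a map $v\in\cB$, put $\bar v_j=\frac12(S_j+S_{j-1})v$ and
\[
 I_a(v)=\sum_j\partial_a\bar v_j\cdot\Delta_jv,\qquad I_{ab}(v)=\sum_j\partial_{ab}\bar v_j\cdot\Delta_jv.
\]
By \eqref{eq:sum}, these are bounded quadratic maps from $\cB$ to $\cB$. Telescoping gives
\[
 \partial_av\cdot\partial_bv=\partial_aI_b+\partial_bI_a-2I_{ab}.
\]
Hence $(T+v)^*\delta=\delta+h$ as soon as
\[
 \partial_aT\cdot v=X_a-I_a(v),\qquad\partial_{ab}T\cdot v=-\tfrac12h^\circ_{ab}-I_{ab}(v).
\]
These equations follow from $v=E(f-I(v))$, where $f=(X,-h^\circ/2)$ and the columns of $E\in C_b^\infty$ are dual to the vectors $\partial_aT,\partial_{ab}T$. For small $\|f\|_\cB$, the contraction principle gives a unique small solution in $\cB$, which depends smoothly on $(E,f)$. Translating $(E,f)$ translates this solution. Since $y\mapsto(E,f)(\cdot+y)$ is smooth with values in $\cB$, so is $y\mapsto v(\cdot+y)$. Thus $v$ is smooth.
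\end{proof}

Let $(M,g)$ be admissible and let $\eta>0$ be small. Anderson's harmonic radius estimate \cite{Anderson}, see also \cite[Theorem~1.2]{Hebey}, gives the following. After $g$ is multiplied by a large constant, every point is the center of a harmonic chart onto $B(0,10)$ in which $\|g-\delta\|_{C^{1,1/2}}\le\eta$. This rescaling affects neither our hypotheses nor our conclusions. Fix a cutoff $0\le\theta\le1$ equal to $1$ on $B(0,3)$ and supported in $B(0,4)$.

\begin{lemma}\label{lem:patch}
There are a family of these charts and tensors $h_i\in C_c^\infty(\R^n)$ with the following properties.
\begin{enumerate}
\item[(i)] In the $i$th chart, $h_i=\theta(g-\delta)-k_i$, where $\|k_i\|_{C^{1,1/2}}+\|\cL k_i\|_{C^{0,1/2}}\le\eta$.
\item[(ii)] Suppose that $\delta+h_i=F_i^*\delta$ for smooth maps $F_i:\R^n\to\R^{N_1}$ with $\sup_i\|D^2F_i\|<\infty$. Then $M$ has a smooth proper isometric embedding into $\R^{N(n,N_1)}$ with bounded second fundamental form.
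\end{enumerate}
\end{lemma}

\begin{proof}
Center the charts at a maximal $1$-separated set $\{p_i\}$. Transplant to each chart a fixed bump function, equal to $1$ on $B(0,3/2)$ and supported in $B(0,2)$. Normalize these to obtain $\chi_i$ with $\sum\chi_i^2=1$. In any chart, at most $C(n)$ of their supports meet $B(0,4)$. The coordinates of an overlapping chart are bounded harmonic functions. So the interior Schauder estimates bound every $\chi_j$ uniformly in $C^{2,1/2}(B(0,4))$.

Let $I:M\to\R^{2n+1}$ be a smooth injective map. For $\rho>0$, put
\[
 V=\Bigl(\rho\sum_jd(p_j,p_1)\chi_j^2,\ f,\ fI\Bigr),\qquad f=\sum_jc_j\chi_j^2,\quad c_j>0.
\]
This map is proper and injective. If the $c_j$ are small enough, then $\|DV\|_{C^{1,1/2}(B(0,4))}\le C\rho$ in every chart. Put $k=V^*\delta+\rho^2\sum d\chi_j^2$, and let $k_i=\theta k$ in the $i$th chart. By the second identity in \eqref{eq:gauss}, property (i) holds for small $\rho$.

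The map $\iota(y)=\rho N_1^{-1/2}(\exp(\sqrt{-N_1}\,y_l/\rho))_l$ is an isometric immersion of $\R^{N_1}$ into the sphere of radius $\rho$ in $\R^{2N_1}$. Consequently
\[
 (\chi_i\,\iota\circ F_i)^*\delta=\chi_i^2(g-k)+\rho^2d\chi_i^2.
\]
Divide the indices into $C(n)$ classes, so that supports in one class are disjoint. Add the maps $\chi_i\,\iota\circ F_i$ within each class, and take the direct sum of the results and $V$. This map induces $g$, and it is proper and injective. Its covariant Hessian, which is its second fundamental form, is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $\eta\le\eta_n/2$. By Proposition~\ref{prop:perturb} and Lemma~\ref{lem:patch}, it suffices to bound $u=\theta(g_{cd}-\delta_{cd})$ in $\cB$, uniformly over the charts. In harmonic coordinates,
\[
 g^{ab}\partial_{ab}g=-2\Ric_g+g^{-1}\star g^{-1}\star Dg\star Dg
\]
by \cite[Lemma~4.1]{DK}. Extend $g^{ab}$ from $B(0,4)$ to uniformly elliptic $C^{1,1/2}$ coefficients on $\R^n$. Fix $x_0$ and put $V^a=(g^{ab}(x_0)-g^{ab})(\partial_bu-\partial_bu(x_0))$. Then
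\[
 g^{ab}(x_0)\partial_{ab}u=f+\operatorname{div}V,\qquad|V(x)|\le C|x-x_0|^{3/2},
\]
where $f+2\theta\Ric_{cd}$ is bounded in $C^{0,1/2}$. In particular, $[f]^*_{\tilde\omega}\le C$ for $\tilde\omega(r)=\omega(r)+r^{1/2}$.

For $j\ge1$, inversion of the constant coefficient operator gives
\[
 4^j\Delta_ju(x_0)=\int2^{jn}K(2^j(x_0-y))(f+\operatorname{div}V)(y)\,dy.
\]
Here $K$ has integral zero and uniformly bounded Schwartz seminorms. The term with $V$ is $O(2^{-j/2})$. Subtract from $f$ its mean on $B(x_0,2^{-j})$. The mean absolute value of the result on $B(x_0,2^{i-j})$ is at most
\[
 C\sum_{l=0}^i\tilde\omega(2^{l-j})\le C2^i\tilde\omega(2^{-j}).
\]
The decay of $K$ now yields $4^j\|\Delta_ju\|\le C\tilde\omega(2^{-j})$. This is summable because $\omega$ is Dini.
\end{proof}

\section{Embeddings beyond the Dini condition in dimension three}\label{sec:three}

Let $n=3$. Let $\cW$ be the space of symmetric bilinear forms $Y_{ab,cd}$ on symmetric matrices, with the tensor inner product. Let $\cW_+$ be the self-dual cone of nonnegative forms. Write $Y=Y^s+Y^c$, where $Y^s$ is totally symmetric and $Y^c$ is orthogonal to the totally symmetric tensors. For a map $U$ and a symmetric tensor field $\gamma$, put
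\[
 G(U)_{ab,cd}=\partial_{ab}U\cdot\partial_{cd}U,\qquad
 (\cG\gamma)_{ab,cd}=-\tfrac12(\partial_{cd}\gamma_{ab}+\partial_{ab}\gamma_{cd}).
\]
The kernel of $Y\mapsto(Y_{ac,bd}-Y_{ad,bc})$ consists of the totally symmetric tensors, and this map sends $\cG\gamma$ to $\cL\gamma$. So $(\cG\gamma)^c$ is a fixed linear function of $\cL\gamma$.

We shall add curvature to a map $U$ one frequency band at a time. Each step changes $G(U)$ by approximately $\cG\gamma$. The first lemma uses the freedom $\gamma\mapsto\gamma+\cD X$ to make this change nearly orthogonal to any given element of $\cW_+$.

\begin{lemma}\label{lem:gauge}
Let $Q\in\cW_+$, $h\in C_c^\infty$, $j\ge1$, and $0<\eps<1/2$. Put $\ell=\log(1/\eps)$. There is a symmetric tensor field $\gamma$ with spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$ such that $\cL\gamma=\Delta_j\cL h$ and
\[
 4^j\|\gamma\|\le C\eps^{-1}\ell^3\|\Delta_j\cL h\|,\qquad
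 \|\langle Q,\cG\gamma\rangle\|\le C\eps\ell^3|Q|\,\|\Delta_j\cL h\|.
\]
The constant is absolute.
\end{lemma}

\begin{proof}
By \eqref{eq:split}, there is $\gamma^0$ with the stated spectrum, $\cL\gamma^0=\Delta_j\cL h$, and $4^j\|\gamma^0\|\le C\|\Delta_j\cL h\|$. Dilate so that the spectrum lies in $\{1/2\le|\xi|\le2\}$. Let $\chi\in C_c^\infty(\R^3\setminus\{0\})$ equal $1$ near this annulus.

Write $Q=\sum_{i=1}^6q_i\otimes q_i$. Regard the matrices $q_i$ also as quadratic polynomials, and put $P=\sum q_i^2$. We may assume $Q\ne0$. After scaling $Q$ and rotating, the maximum of $P$ on the unit sphere is $P(e_1)=1$. Then $|Q|$ is comparable to $1$, and $P$ is monic in $\xi_1$ with no term of degree three in $\xi_1$. We have
\[
 \langle Q,\cG(\gamma^0+\cD X)\rangle=-\sum_iq_i(\partial)\langle q_i,\gamma^0\rangle-\tfrac12(\nabla P)(\partial)\cdot X.
\]
It is therefore enough to find, for each $q=q_i$, a vector kernel $K_i$ with
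\begin{equation}\label{eq:kernel}
 \|K_i\|_{L^1}\le C\eps^{-1}\ell^3,\qquad\|q(\partial)\check\chi-(\nabla P)(\partial)\cdot K_i\|_{L^1}\le C\eps\ell^3.
\end{equation}
Indeed, we then take $X=-2\operatorname{Re}\sum K_i*\langle q_i,\gamma^0\rangle$.

Split $\chi$ by a fixed partition of unity. Near the $\xi_1$-axis, $P$ is bounded below and Euler's identity gives $\chi q=(\chi q\xi/4P)\cdot\nabla P$, which settles that piece. For the other pieces, after permuting and reflecting the last two coordinates, we may assume $\xi_3\ge c$ on $\operatorname{supp}\chi$. Then $(u,v)=(\xi_1,\xi_2)/\xi_3$ ranges in a fixed square. Write $p=P(u,v,1)$ and $q=q(u,v,1)$, and let primes denote $u$-derivatives.

\emph{Step 1: division.} We construct $C^2$ functions $f_1,f_2$ on the square with
\begin{equation}\label{eq:division}
 q=f_1(p+\eps^2)+f_2p',\qquad|f_i|+(|u|+\sqrt\eps)|f_i'|\le C/\eps.
\end{equation}
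At a given point put $\sigma=(p+(p'')^2+\eps^2)^{1/4}$. Suppressing $v$, we have
\begin{equation}\label{eq:even}
 p(u+s)+p(u-s)=2p(u)+p''(u)s^2+2s^4.
\end{equation}
Thus $0\le q^2\le p\le C\sigma^4$ on $[u-\sigma,u+\sigma]$. Since these are polynomials, $|p^{(l)}|\le C\sigma^{4-l}$ and $|q^{(l)}|\le C\sigma^{2-l}$ there. As $p'''=24u$, it follows that $c(|u|+\sqrt\eps)\le\sigma\le C$.

Fix an absolute $c_1\le1/4$ such that $|p''(u+s)-p''(u)|\le\sigma^2/4$ for $|s|\le c_1\sigma$. Let $c_0=c_1^2/32$. Where $p+\eps^2\ge\frac12c_0(p'')^2$, the quantity $p+\eps^2$ is comparable to $\sigma^4$. In this region the pair $(q/(p+\eps^2),0)$ satisfies \eqref{eq:division}.

Where $p+\eps^2<2c_0(p'')^2$, we have $|p''|\ge\sigma^2/2$ and $p\le c_1^2\sigma^4/16$. Then \eqref{eq:even} with $s=c_1\sigma$ forces $p''>0$. Hence $p''\ge\sigma^2/4$ on $(u-c_1\sigma,u+c_1\sigma)$. If $p$ were monotone on this interval, then $p(u)\ge c_1^2\sigma^4/8$, which is false. So $p'$ has a unique zero $u_0$ in the interval. It is locally independent of $u$ and smooth in $v$. In this region take
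\[
 f_1=\frac{q(u_0)}{p(u_0)+\eps^2},\qquad
 f_2=\frac{\int_0^1(q'-f_1p')(u_0+s(u-u_0))\,ds}{\int_0^1p''(u_0+s(u-u_0))\,ds},
\]
with $f_1$ held constant in the integral. The identity in \eqref{eq:division} holds, because $q-f_1(p+\eps^2)$ and $p'$ both vanish at $u_0$. Also $f_1'=0$, $|f_1|\le1/\eps$ since $q^2\le p$, and
\[
 |f_2|+\sigma|f_2'|\le C(\sigma^{-1}+\sigma/\eps)\le C/\eps.
\]

Take a convex combination of the two pairs, giving the second the weight $\vartheta(c_0(p'')^2/(p+\eps^2))$. Here $\vartheta$ is a fixed $C^2$ piecewise polynomial, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The weight has $u$-derivative $O(1/\sigma)$, so \eqref{eq:division} follows.

\emph{Step 2: kernels.} Let $f$ be $f_1$ or $f_2$. Both $f$ and $f'$ are semialgebraic jointly in $u,v,\eps$ and the coefficients of the $q_i$. As functions of $v$, they therefore have a uniformly bounded number of intervals of monotonicity \cite[Chapter~3]{vdD}. So \eqref{eq:division} gives
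\[
 \iint|\partial_u\partial_vf|\le C\int\sup_v|f'|\,du\le C\ell/\eps,
\]
and the same bound for the variation of $f$ along the edges of the square. Hence $f$ is an integral of indicators of quadrants $\{u\ge u_1,\ v\ge v_1\}$, against a signed measure of mass at most $C\ell/\eps$.

In the variables $\xi$, a bounded shear takes such a quadrant to $\{\xi_1,\xi_2\ge0\}$. By integration by parts, the product of this indicator with a test function has inverse Fourier transform bounded by
\[
 C(1+|y_1|)^{-1}(1+|y_2|)^{-1}(1+|y_3|)^{-2}.
\]
Let $R=\eps^{-2}$. For any fixed smooth $a(\xi)$, the inverse transform of $a\chi f$ thus has $L^1(B(0,2R))$ norm at most $C\ell^3/\eps$.

Homogenizing \eqref{eq:division} gives
\[
 \chi q(\xi)=\mu\cdot\nabla P+\eps^2\mu_0,\qquad
 \mu=\chi\bigl(\tfrac14\xi_3^{-2}f_1\xi+\xi_3^{-1}f_2e_1\bigr),\quad\mu_0=\chi\xi_3^2f_1.
\]
The preceding $L^1$ bound applies to $\check\mu_0$, and to $\check\mu$ with its first two derivatives. Transform this identity and multiply it by $\varrho(y/R)$, where $\varrho=1$ on $B(0,1)$ and $\operatorname{supp}\varrho\subset B(0,2)$. Commuting the cutoff with $(\nabla P)(\partial)$ costs $CR^{-1}\ell^3/\eps$ in $L^1$. Removing it from the Schwartz function $q(\partial)\check\chi$ costs $C/R$. So a unimodular constant multiple of $\varrho(y/R)\check\mu(y)$ satisfies \eqref{eq:kernel}.
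\end{proof}

The next lemma supplies the form $Q$, together with a correction that keeps $G(U)$ positive definite. For $0<\tau\le1$, give $\cW$ the inner product with norm
\[
 |Y|_\tau^2=|Y^s|^2+\tau^{-1}|Y^c|^2.
\]
Let $Z_\tau(Y)$ be the element of $Y+\cW_+$ of least norm. The map $Z_\tau$ is the identity minus the projection onto a closed convex cone, so it is $1$-Lipschitz for $|\cdot|_\tau$.

\begin{lemma}\label{lem:projection}
Let $Z=Z_\tau(Y)$, and define $Q$ by $\langle Q,\cdot\rangle=\langle Z,\cdot\rangle_\tau$. Then
\[
 Q\in\cW_+,\qquad|Q|\le C|Y|_\tau,\qquad|Z^c|\le C\tau|Y|_\tau.
\]
If $|Y|_\tau\le1$ and $|Y^c|\le\tau$, there is $\Theta=\sum_{i=1}^{15}c_i^2\xi_i^{\otimes4}$, with $|\xi_i|=1$ and $|c_i|\le C$, such that
\[
 |\Theta-(Z-Y)|\le C\tau,\qquad\langle Q,\Theta\rangle\le C\tau.
\]
\end{lemma}

\begin{proof}
Put $\Pi=Z-Y\in\cW_+$. Minimality gives $Q\in\cW_+$, $\langle Q,\Pi\rangle=0$, and $|Z|_\tau\le|Y|_\tau$. The tensor $\Omega=\int_{S^2}\xi^{\otimes4}$ is totally symmetric and positive definite. Hence $|Q|\le C\langle Q,\Omega\rangle\le C|Q^s|$. Since $Q^s=Z^s$ and $Z^c=\tau Q^c$, the first assertions follow.

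Under the additional hypotheses, $|\Pi^c|\le C\tau$. So $\Theta=\Pi^s+C'\tau\Omega$ belongs to $\cW_+$ for a large absolute $C'$, and it satisfies both estimates. Suppose it were outside the closed convex cone generated by the $\xi^{\otimes4}$. Separation would give a totally symmetric $P$, nonnegative as a quartic, with $\langle P,\Theta\rangle<0$. By Hilbert's theorem \cite{Hilbert}, every nonnegative quartic form in three variables is a sum of squares of quadratic forms $q_i$. Then $\langle P,\Theta\rangle=\sum\Theta(q_i,q_i)\ge0$, a contradiction. This is the standard dual form of Hilbert's theorem; see \cite{Reznick}. Carath\'eodory's theorem gives fifteen terms, and taking traces bounds their coefficients.
\end{proof}

\begin{proposition}\label{prop:iteration}
Let $\alpha>3/4$ and $\eta>0$. Let $h\in C_c^\infty(\R^3)$ satisfy
\[
 \|h\|_{C^{1,1/2}}+\|\cL h\|+[\cL h]_{\omega_\alpha}\le\Lambda.
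\]
There is $U\in C_b^\infty(\R^3,\R^{N_0})$, with $N_0$ absolute, such that
\[
 \|U^*\delta-\delta\|\le\eta,\qquad\|D^2U\|+\cN(\delta+h-U^*\delta)\le C(\alpha,\eta,\Lambda).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: parameters.} Fix $1/4<\beta<\min\{\alpha,1\}/3$, and put
\[
 \eps_k=k^{-\beta},\quad\tau_k=\eps_k^2,\quad j_k=\lfloor4k\log_2k\rfloor,\quad\lambda_k=2^{j_k},\quad s_k=k^2/\lambda_k.
\]
Then $\lambda_{k+1}/\lambda_k$ is comparable to $k^4$, $k^{-1}\le\eps_k^3$, and $\sum\eps_k^4\log k<\infty$. We start at a large index $k_0=k_0(\alpha,\eta,\Lambda)$. The constants in Steps 1--4 do not depend on $k_0$.

The modulus of $\cL h$ gives $\|(1-S_j)\cL h\|\le Ck^{-\alpha}$ for $j\ge j_k$. Note that $k^{-\alpha}\log^5k=o(\eps_k^3)$. Put $h_k=(S_{j_{k+1}}-S_{j_k})h$. Apply Lemma~\ref{lem:gauge} with $\eps=\eps_k$ to the $O(\log k)$ indices $j_k<j\le j_{k+1}$, and add. For every $Q\in\cW_+$ we obtain a tensor $\gamma$ with
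\begin{equation}\label{eq:gamma}
\begin{gathered}
 \cL\gamma=\cL h_k,\qquad\|(\cG\gamma)^c\|\le\eps_k^3,\qquad\|\langle Q,\cG\gamma\rangle\|\le\eps_k^4|Q|,\\
 \|D^l\gamma\|\le\lambda_k^{l-2}\eps_k^2/\log k\quad(l\le2),\qquad\|D^3\gamma\|\le\lambda_{k+1}.
\end{gathered}
\end{equation}

Set $U_k=T$ for $k\le k_0$. We shall construct $U_{k+1}=U_k+u_k$ and follow the field
\[
 Y_k=\bigl(G(U_k)-G(T)\bigr)^s-\bigl(\cG(1-S_{j_k})h\bigr)^c.
\]
It satisfies $\|Y_k^c\|\le\eps_k^3$ for $k\ge k_0-1$. The induction hypothesis is that, up to index $k$, the tensors
\begin{equation}\label{eq:gram}
 \partial_aU_k\cdot\partial_bU_k,\qquad\partial_aU_k\cdot\partial_{bc}U_k,\qquad G(U_k)
\end{equation}
are within $\eta_0$ of their values for $T$. Here $\eta_0\le\min\{\eta,1/2\}$ is so small that the nine vectors $\partial_aU_k,\partial_{ab}U_k$ then have a uniformly invertible Gram matrix. We call these vectors the \emph{jet} of $U_k$.

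\emph{Step 2: the increment.} Choose functions $\psi_z$, $z\in s_k\Z^3$, supported in the cubes $z+(-s_k,s_k)^3$, with $\sum\psi_z^2=1$ and $\|D^l\psi_z\|\le C_ls_k^{-l}$. Apply Lemma~\ref{lem:projection} to $Y_{k-1}(z)$ with $\tau=\tau_k$. This gives $Q_z$ and $\Theta_z=\sum c_i^2\xi_i^{\otimes4}$. Let $\gamma_z$ satisfy \eqref{eq:gamma} for $Q_z$.

Let $\cO_z$ be the span of the jet of $U_{k-1}$ at $z$. Define $v_z:\R^3\to\cO_z$ by
\[
 v_z\cdot\partial_aU_{k-1}(z)=0,\qquad v_z\cdot\partial_{ab}U_{k-1}(z)=-\tfrac12(\gamma_z)_{ab},
\]
and put
\[
 w_z(x)=\frac{\eps_k}{\lambda_k^2}\sum_{i=1}^{15}c_i\bigl(\cos(\lambda_k\xi_i\cdot x)\nu_i+\sin(\lambda_k\xi_i\cdot x)\nu_i'\bigr).
\]
Here the $\nu_i,\nu_i'$ form an orthonormal basis of a $30$-dimensional space $\cV_z$, so $G(w_z)=\eps_k^2\Theta_z$. We choose the spaces $\cV_z$ one at a time. For every cube $z'$ of stage $k-1$ or $k$ that meets the cube $z$, including $z$ itself, we require $\cV_z\perp\cO_{z'}$. We also require $\cV_z\perp\cV_{z'}$ if the latter has been chosen. There are at most $54$ such cubes, so $N_0=54\cdot39$ suffices. Finally, set
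\[
 u_k=\sum_z(\psi_z^2v_z+\psi_zw_z).
\]
Since $s_k\lambda_k=k^2$, we have
\begin{equation}\label{eq:uk}
\begin{gathered}
 \|D^lu_k\|\le C\lambda_k^{l-2}\quad(l\le2),\qquad\|D^3u_k\|\le C\lambda_{k+1},\\
 D^2u_k=\sum_z(\psi_z^2D^2v_z+\psi_zD^2w_z)+O(k^{-2}).
\end{gathered}
\end{equation}

\emph{Step 3: the change of the Gram matrix.} The bounds \eqref{eq:uk} at earlier stages give $\|D^3U_{k-1}\|\le C\lambda_{k-1}$. So the jet of $U_{k-1}$ varies by $O(k^{-2})$ on a cube of stage $k$. Expand $G(U_{k-1}+u_{k-1}+u_k)$ and consider the terms containing $u_k$.

The cross term with $U_{k-1}$ is $\sum\psi_z^2\cG\gamma_z+O(k^{-2})$. By orthogonality and $\|D^2v_z\|\le C\eps_k^2$, the term $G(u_k)$ is $\eps_k^2\sum\psi_z^2\Theta_z+O(\eps_k^4)$.

For the cross term with $u_{k-1}$, let $x$ lie in a cube $z$ of stage $k$ and a cube $z'$ of stage $k-1$. The products involving $w_z$ vanish, and $D^2v_z\cdot D^2v_{z'}=O(\eps_k^4)$. It remains to estimate $D^2v_z\cdot D^2w_{z'}$. Up to $O(k^{-2})$, the jet of $U_{k-1}$ at $z$ is the jet of $U_{k-2}$ at $z'$ plus the jet of $u_{k-2}$ at $x$. Both are orthogonal to $\cV_{z'}$. So this product is $O(k^{-2})$.

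With $D_z=\cG\gamma_z+\eps_k^2\Theta_z$, we conclude that
\begin{equation}\label{eq:G}
 G(U_{k+1})-G(U_k)=\sum\psi_z^2D_z+O(\eps_k^4).
\end{equation}
Since $D_z^c=(\cG h_k)^c=Y_{k+1}^c-Y_k^c$ for every $z$, it follows that
\begin{equation}\label{eq:Y}
 Y_{k+1}-Y_k=\sum\psi_z^2D_z+O(\eps_k^4),\qquad|D_z|_{\tau_k}\le C\eps_k^2,
\end{equation}
with a totally symmetric error. Moreover, $v_z$ and $w_z$ are orthogonal to $\partial_aU_{k-1}(z)$. So \eqref{eq:uk} shows that the first two tensors in \eqref{eq:gram} change by $O(\lambda_k^{-1})$ and $O(k^{-2})$ respectively.

\emph{Step 4: closing the induction.} Fix $x$, and write $\tau=\tau_k$ and $Z_k=Z_\tau(Y_k(x))$. If $\psi_z(x)\ne0$, then
\begin{equation}\label{eq:lag}
 |Y_k(x)-Y_{k-1}(z)|_\tau\le C\eps_k^2.
\end{equation}
For the totally symmetric parts, this follows from \eqref{eq:Y} at stage $k-1$ and the bound on the variation of the jet. When $k=k_0$ those parts vanish. The other parts are $O(\eps_k^3)$.

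The Lipschitz property of $Z_\tau$, together with \eqref{eq:gamma} and Lemma~\ref{lem:projection}, now gives
\[
 \langle Z_k,D_z\rangle_\tau\le\langle Q_z,D_z\rangle+C\eps_k^2|D_z|_\tau\le C\eps_k^4.
\]
By minimality and \eqref{eq:Y},
\[
 |Z_\tau(Y_{k+1})|_\tau^2\le|Z_k+Y_{k+1}-Y_k|_\tau^2\le|Z_k|_\tau^2+C\eps_k^4.
\]
Since $|Z_\tau(Y_{k+1})^c|\le C\tau$, replacing $\tau_k$ by $\tau_{k+1}$ raises the minimum by at most $C\tau_k^2(\tau_{k+1}^{-1}-\tau_k^{-1})\le C\eps_k^4$. Initially $|Z_{k_0}|_{\tau_{k_0}}^2\le\eps_{k_0}^4$. Therefore
\[
 |Z_k|^2\le|Z_k|_{\tau_k}^2\le C\sum_{i\ge k_0}\eps_i^4
\]
at every stage reached. The right side tends to zero as $k_0\to\infty$.

Next, Lemma~\ref{lem:projection} and \eqref{eq:lag} give $\Theta_z=Z_k-Y_k(x)+O(\eps_k^2)$. Insert this in \eqref{eq:Y} and use \eqref{eq:gamma}:
\[
 |Y_{k+1}|\le(1-\eps_k^2)|Y_k|+\eps_k^2\bigl(|Z_k|+C/\log k\bigr).
\]
For large $k_0$, the bound $|Y_k|\le\eta_0/2$ is thus preserved. Summing \eqref{eq:G} and \eqref{eq:Y} gives
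\[
 G(U_{k+1})-G(T)=Y_{k+1}-Y_{k_0}+O\Bigl(\sum_{i\ge k_0}\eps_i^4\Bigr).
\]
The changes of the other two tensors in \eqref{eq:gram} are summable. So the induction hypothesis holds at $k+1$, if $k_0$ is large enough.

\emph{Step 5: the remainder.} For $K>k_0$ we have
\[
 \delta+h-U_K^*\delta=S_{j_{k_0}}h+(1-S_{j_K})h+\sum_{k_0\le k<K}f_k,\qquad f_k=h_k-U_{k+1}^*\delta+U_k^*\delta.
\]
By \eqref{eq:uk}, Step 3, and the $C^{1,1/2}$ bound for $h$,
\[
 \|f_k\|\le C/\lambda_k,\qquad\|Df_k\|\le Ck^{-2},\qquad\|D^2f_k\|\le C\lambda_{k+1}.
\]
By \eqref{eq:gauss}, \eqref{eq:uk}, and \eqref{eq:G}, we also have $\|\cL f_k\|\le C\eps_k^4$ and $\|D\cL f_k\|\le C\lambda_{k+1}$.

To treat low frequencies, put $V=U_k+U_{k+1}$. The tensor $\cR(D^2U_{k+1})-\cR(D^2U_k)$ is a linear combination of the expressions
\[
 \partial_c(\partial_au_k\cdot\partial_{bd}V)-\partial_d(\partial_au_k\cdot\partial_{bc}V).
\]
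These are first derivatives of functions of size $O(1/\lambda_k)$. Also $\Delta_jh_k=0$ for $j<j_k$. Altogether,
\[
 2^j\|\Delta_jf_k\|+\|\Delta_j\cL f_k\|\le C\min\{2^j/\lambda_k,\ \eps_k^4,\ 2^{-j}\lambda_{k+1}\}.
\]
Hence $\cN(f_k)\le C\eps_k^4\log k$, which is summable. The term $\cN(S_{j_{k_0}}h)$ is bounded in terms of $k_0$ and $\Lambda$. Since $h\in C_c^\infty$, we can choose $K$ with $\cN((1-S_{j_K})h)\le1$. Then $U=U_K$ satisfies the required estimates. It belongs to $C_b^\infty$, because only finitely many stages were used.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}(a)]
Apply Lemma~\ref{lem:patch} with $\eta\le\eta_3/5$. By \eqref{eq:gauss}, the tensors $\cL h_i-\theta\Rm_g$ are bounded in $C^{0,1/2}$. In dimension three, $\Rm_g$ is linear in $\Ric_g$, with coefficients smooth in $g$. So the tensors $2h_i$ satisfy the hypothesis of Proposition~\ref{prop:iteration} with a common $\Lambda$.

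Let $U^i$ be the resulting maps, and put $h_i'=\delta+2h_i-(U^i)^*\delta$. Then $\|h_i'\|\le5\eta\le\eta_3$, and $\cN(h_i')$ is uniformly bounded. Proposition~\ref{prop:perturb} gives maps $F_i'$ that induce $\delta+h_i'$. The maps $F_i=2^{-1/2}(U^i,F_i')$ induce $\delta+h_i$ and have uniformly bounded Hessians. Lemma~\ref{lem:patch}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The statement for $\mo_g$ is Theorem~\ref{thm:main}(a),(b). For $\osc_g$ and $n\ge4$, use parts (a) and (c). For $n=3$, the modulus $\omega_1$ is not Dini, but it guarantees an embedding by Theorem~\ref{thm:three}(a). The same is true for a surface $M$: embed $M\times\R$ and restrict to a totally geodesic slice.
\end{proof}

\end{document}
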